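# The quantum Riemann–Hilbert–Birkhoff map for reductive groups and any number of poles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We quantize the monodromy map of meromorphic $G$-connections on the Riemann sphere. Here $G$ is any connected reductive group, and there may be any number of poles of any order, with regular semisimple leading terms at the irregular ones. The quantum Stokes, connection and monodromy matrices are holomorphic on the whole moduli space and obey one exchange relation and one fusion relation. The resulting algebra homomorphism is injective. For fixed irregular type it is a local isomorphism at every nonresonant point.

## 1. Known results and what is new

The Riemann–Hilbert–Birkhoff (RHB) map sends a meromorphic connection to its monodromy data [JMU]. Boalch proved that it is Poisson, for any number of poles with regular semisimple leading terms [B1, B2]. To my knowledge, the best previous quantizations in the irregular case are the following. Each has a single irregular pole.

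- **A pole of order two.** For semisimple $\mathfrak g$, Toledano Laredo and Xu [TL, TLX] quantize the Taylor series of the map at the origin by an algebra isomorphism. RLL relations for $\mathfrak{gl}_n$ and $\mathfrak{gl}(m|n)$ are proved in [X1, LWX].
- **A pole of any order.** Xu [X2] proves exchange relations for $\mathfrak{gl}_n$ in the vector representation, over a coefficient algebra completed at the origin. He deduces an algebra homomorphism. He does not prove that it is injective, or that its source is a flat deformation, and he does not determine its image.

We improve the main theorem of [X2] in four ways.

1. We allow every reductive group and all its finite-dimensional representations.
2. We allow any number of poles, and include connection and monodromy matrices.
3. We work on the whole moduli space, not only in a formal neighbourhood of one point.
4. We show that the relations are complete. They define a flat deformation, and the quantum RHB map is injective and locally an isomorphism.

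These are Theorems A and B. Section 9 recovers Xu's relations.

Theorem C answers the question in [X2] of how the quantum Stokes matrices vary with the irregular type. A flat quantum isomonodromy connection on conformal blocks was recently constructed by Sun [S]. The new point in Theorem C is that the quantum monodromy data form a complete set of first integrals of the quantum Jimbo–Miwa–Ueno equations. Throughout, $\hbar$ is formal.

The use of a two-point Knizhnik–Zamolodchikov system comes from [X1, X2], and the twist comes from [TL]. We replace Borel summation by an integral equation of Levinson's type. The Liouville arguments in §§7–8 follow [JMU]. Algebras attached to systems of arcs go back to [FR, AGS].

## 2. Statements

### 2.1 Notation

Let $G$ be a connected complex reductive group, $T$ a maximal torus, and $N_\pm$ opposite maximal unipotent subgroups. Let $\mathfrak h\subset\mathfrak g$ be the Lie algebras of $T\subset G$. Fix a nondegenerate invariant symmetric form, dual bases $X_i,X^i$, and root vectors with $(e_\alpha,e_{-\alpha})=1$. Put $q=e^{\pi i\hbar}$ and, summing over all roots,
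$$\Omega=\sum X_i\otimes X^i=\Omega_0+\sum_\alpha e_\alpha\otimes e_{-\alpha},\qquad \kappa=\tfrac12\sum_\alpha e_\alpha e_{-\alpha},\qquad C_{\mathfrak g}=\sum X_iX^i=C_{\mathfrak h}+2\kappa .$$

A *matrix* over an algebra $\mathcal A$ is a family $M^V\in\mathcal A\otimes\operatorname{End}V$, natural in the finite-dimensional $G$-module $V$. Superscripts $1,2$ denote tensor legs, and $\Delta M=M^{V_1\otimes V_2}$. We write $M_{(\beta)}$ for the component of weight $\beta$ in $\operatorname{End}V$.

### 2.2 The quantum connection

Fix a finite set $\Sigma\subset\mathbb C$ and integers $p_a\ge0$ for $a\in\Sigma$. Assume that $I=\{a:p_a>0\}$ is nonempty, and fix $o\in I$. We drop the index $a$ when only one pole is involved.

To each pole attach the following generators over $\mathbb C[\hbar]$, linear in $X\in\mathfrak g$. Generators at different poles commute.

- Elements $\rho(X)$ with $[\rho(X),\rho(Y)]=\hbar\rho([X,Y])$.
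- If $a\in I$, the commutative algebra $\mathbb C[G]$. Its tautological matrix $g$ satisfies $[\rho(X),g]=-\hbar Xg$.
- If $a\in I$, elements $X[k]$ for $k\ge1$, commuting with the previous generators. They satisfy $[X[k],Y[l]]=\hbar[X,Y][k+l]$, $e_\alpha[p]=0$, and $X[k]=0$ for $k>p$.

Set $\rho=\sum\rho(X_i)\otimes X^i$ and $B_k=\sum X_i[k]\otimes X^i$. The matrix $u=B_p$ is $\mathfrak h$-valued and has central entries. We study $F'=AF$, where
$$A(z)=\sum_{a\in\Sigma}\frac{\rho_a}{z-a}+\sum_{a\in I}\sum_{k=1}^{p_a}\frac{g_aB_{a,k}\,g_a^{-1}}{(z-a)^{k+1}}.$$
The relations give
$$g_a^2A^1(z)=\Big(A^1(z)+\frac{\hbar\Omega}{z-a}\Big)g_a^2. \tag{1}$$
The coefficients $A_k$ of $(z-a)^{-k-1}$ satisfy $[A_k^1,A_l^2]=-\hbar[\Omega,A^2_{k+l}]$. Summing over $k,l\ge0$ shows that the following operators commute:
$$\nabla_1=\partial_{z_1}-A^1(z_1)-\frac{\hbar\Omega}{z_1-z_2},\qquad \nabla_2=\partial_{z_2}-A^2(z_2)-\frac{\hbar\Omega}{z_2-z_1}.$$

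Fix angles $\theta_a$ for $a\in I$, and let
$$\mathcal T=\{\mu\in\mathfrak h:\operatorname{Im}\alpha(\mu)>0\text{ for all }\alpha>0\}.$$
Let $\widetilde{\mathcal M}$ be the connected manifold of classical values $(\rho_a,g_a,B_{a,k})$ with $\mu_a:=e^{-ip_a\theta_a}u_a\in\mathcal T$. Every connection on the trivial bundle with regular semisimple leading terms at its irregular poles, and at most a simple pole at $\infty$, occurs for suitable $\theta_a$. The group $G$ acts freely by $\rho\mapsto h\rho h^{-1}$, $g\mapsto hg$. Put $\mathcal M=\widetilde{\mathcal M}/G\cong\{g_o=1\}$.

Use PBW symmetrization, with functions on $G$ placed on the left. The product becomes a $G$-invariant star product $\star=\sum\hbar^k\mathsf m_k$. By the Baker–Campbell–Hausdorff formula, $\mathsf m_k$ is bidifferential of order at most $k$ in each argument and contains no derivative in the $u_a$. Hence $\star$ extends to holomorphic functions. All products below are star products unless called classical.

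**Proposition 1.** *For $a\in I$ there are a matrix $H=1+\sum_{k=1}^pH_k(z-a)^k$, an $\mathfrak h$-valued polynomial $Q=-\frac up(z-a)^{-p}+\cdots$ in $(z-a)^{-1}$ without constant term, and an $\mathfrak h$-valued $\Lambda$, such that*
$$(gH)^{-1}(\partial_z-A)\,gH=\partial_z-Q'-\frac{L}{z-a}+O(1), \tag{2}$$
$$L=\Lambda+\hbar c,\qquad c=-C_{\mathfrak g}-(p-1)\kappa .$$
*Their entries are $G$-invariant and regular once the $\alpha(u)$ are inverted. The entries of $Q$ are central. Those of $\Lambda$ commute with each other, with those of $A$, and with all generators at other poles. Moreover*
$$\Lambda^1g^2=g^2(\Lambda^1-\hbar\Omega_0). \tag{3}$$

A *sector* is a pair $v=(a,j)$ with $a\in I$ and $j\in\mathbb Z/2p_a$. Put
$$\theta_v=\theta_a+\frac{j\pi}p,\qquad \zeta=e^{-i\theta_v}(z-a),\qquad x=\frac1\zeta,\qquad w=\frac{x^p}p,\qquad E_v=e^{Q}\zeta^{L}.$$
We identify $v$ with the region $|\arg\zeta|<\pi/2p$ near $a$. There $Q=\mu_vw+O(|w|^{1-1/p})$, with $\mu_v=(-1)^{j+1}\mu_a$.

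A point is *generic for $V$* if $\operatorname{Im}\beta(\mu_a)\ne0$ for all $a\in I$ and all nonzero weights $\beta$ of $\operatorname{End}V$. This condition is open and dense.

### 2.3 The twist

Consider the equation
$$\Upsilon'(s)=(\mu^1+\hbar\Omega/s)\,\Upsilon(s). \tag{4}$$
Let $\Upsilon_0=(1+O(s))s^{\hbar\Omega}$ be its solution normalized at $0$. Let $\Upsilon_\infty=(1+o(1))e^{s\mu^1}s^{\hbar\Omega_0}$ be the solution normalized at infinity in $\operatorname{Re}s>0$. Put $J(\mu)=\Upsilon_0^{-1}\Upsilon_\infty$. We use the following result.

**Theorem** ([TL]; see [TLX, §§1.2–1.3]). *For purely imaginary $\mu\in\mathcal T$, the element $J(\mu)\in1+\hbar U\mathfrak g^{\otimes2}[[\hbar]]$ exists, is smooth in $\mu$, and satisfies*
$$dJ=\hbar\big(\Delta(\mathsf k)J-J(\mathsf k^1+\mathsf k^2)\big),\qquad \mathsf k=\tfrac12\sum_\alpha e_\alpha e_{-\alpha}\,d\log\alpha .$$
*The Casimir connection $d-\hbar\mathsf k$ is flat.*

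These papers use the variable $is$. This changes $J$ by a gauge transformation by $q^{\kappa/2}$, which commutes with $\mathsf k$. The centre of $\mathfrak g$ does not contribute to $J$.

Fix an imaginary $\mu_*\in\mathcal T$ and put $J=J(\mu_*)$. Let $\Psi$ solve $d\Psi=\hbar\mathsf k\Psi$ on $\mathcal T$ with $\Psi(\mu_*)=1$, and put $\Psi_a=\Psi(\mu_a)$. For imaginary $\mu$ the theorem gives
$$J(\mu)=\Delta(\Psi)\,J\,(\Psi\otimes\Psi)^{-1}. \tag{5}$$
Set
$$J_v=J\quad(j\text{ odd}),\qquad J_v=J^{21}\quad(j\text{ even}),\qquad R_v=(J_v^{21})^{-1}q^{\Omega}J_v .$$
By [TLX], $U\mathfrak g[[\hbar]]$ twisted by $J_v$ is isomorphic to the Drinfeld–Jimbo quantum group and has universal $R$-matrix $R_v$. The proofs do not use this identification.

### 2.4 The theorems

An *end* is a short ray issuing from an irregular pole inside one of its sectors. For distinct ends $\ell\subset v$ and $\ell'\subset v'$ define
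$$\mathsf R(\ell,\ell')=\begin{cases}1&\text{if the poles differ},\\ e^{i(\pi-\varphi)\hbar\Omega_0}&\text{if the poles agree and }\theta_{v'}-\theta_v\equiv\varphi\in(0,2\pi),\\ R_v&\text{if }v=v'\text{ and }\ell'\text{ is counterclockwise from }\ell,\\ (R_v^{21})^{-1}&\text{if }v=v'\text{ and }\ell'\text{ is clockwise from }\ell.\end{cases}$$

An *arc* $\gamma$ is a smooth immersed path in $\mathbb C\setminus\Sigma$ from an end $\ell\subset v$ at $a$ to an end $\ell'\subset v'$ at $a'$. Let $\tau(\gamma)$ be the total turning angle of its tangent plus $\arg\zeta_v(\ell)-\arg\zeta_{v'}(\ell')$. The *Stokes arc* $\sigma_v$ goes from $(a,j)$ to $(a,j+1)$ near $a$, crossing the ray $\arg\zeta_v=\pi/2p$.

**Theorem A.** *For each sector $v$ there is a unique invertible matrix solution $F_v$ over $\mathcal O(\widetilde{\mathcal M})[[\hbar]]$ with $F_v=g(1+o(1))E_v$ in $v$ near generic points. The matrices*
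$$M_\gamma=\Psi_{a'}^{-1}F_{v'}^{-1}F_v\Psi_a\qquad(F_v\text{ continued along }\gamma)$$
*have entries in $\mathcal O(\mathcal M)[[\hbar]]$ and satisfy the following relations.*

**(E) Exchange.** *If $\gamma_1,\gamma_2$ are disjoint and $\gamma_i$ runs from $\ell_i$ to $\ell_i'$, then*
$$M_{\gamma_1}^1\,\mathsf R(\ell_1,\ell_2')\,M_{\gamma_2}^2=\mathsf R(\ell_1',\ell_2')\,M_{\gamma_2}^2\,\mathsf R(\ell_1',\ell_2)^{-1}M_{\gamma_1}^1\,\mathsf R(\ell_1,\ell_2).$$

**(F) Fusion.** *If $\gamma$ is simple, then*
$$(J_{v'}^{21})^{-1}e^{i\tau(\gamma)\hbar\Omega}\,\Delta(M_\gamma)\,J_v=M_\gamma^1\,\mathsf R(\ell,\ell')\,M_\gamma^2 .$$

**(T) Triangularity.** *The weight zero part of $M_{\sigma_v}$ is $e^{\pi iL/p}$. Its other weights are sums of negative roots for $j$ odd, and sums of positive roots for $j$ even.*

**(W) Weights.** *For $b\in I$, $[\Lambda_b^1,M_\gamma^2]=\hbar(\delta_{ba'}\Omega_0M_\gamma^2-\delta_{ba}M_\gamma^2\Omega_0)$.*

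Choose a system $\mathcal G$ of disjoint simple arcs consisting of all Stokes arcs, an arc from $o$ to each other irregular pole, and a loop from $o$ around each finite simple pole. These generate the fundamental groupoid based at the sectors. The space of classical monodromy data is
$$\mathcal M_B=\prod_{a\in I}\big((N_-\times N_+)^{p_a}\times T\big)\times G^{|\Sigma|-1}.$$

Let $\mathcal B$ be the $\hbar$-adically complete algebra generated by the entries of matrices $\mathbf M_\gamma$, $\gamma\in\mathcal G$, with these relations:

- $\mathbf M_\gamma=1$ in the trivial module;
- (E) for distinct arcs, and (F) for each arc;
- the weight components excluded by (T) vanish, and $(\mathbf M_{\sigma_v})_{(0)}$ depends only on the pole of $v$.

Call $y\in\mathcal M$ *nonresonant* if, at each simple pole including $\infty$, the adjoint action of the residue has no nonzero integer eigenvalue.

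**Theorem B.** *The algebra $\mathcal B$ is a flat deformation of $\mathbb C[\mathcal M_B]$. The assignment $\mathbf M_\gamma\mapsto M_\gamma$ is an injective homomorphism*
$$\nu_\hbar:\mathcal B\to(\mathcal O(\mathcal M)[[\hbar]],\star)$$
*that reduces modulo $\hbar$ to pullback by the RHB map $\nu:\mathcal M\to\mathcal M_B$. At every nonresonant $y$ it induces an isomorphism*
$$\widehat{\mathcal B}_{\nu(y)}[[t]]\xrightarrow{\ \sim\ }(\widehat{\mathcal O}_{\mathcal M,y}[[\hbar]],\star). \tag{6}$$
*Here hats denote completions at maximal ideals, and the central variables $t$ map to the coefficients of the $Q_a-Q_a(y)$.*

Put $\mathsf A=g_o^{-1}Ag_o$ and $\mathsf g_a=g_o^{-1}g_a$. Let $\mathbb C[\mathcal M]$ be the ring of invariant regular functions with the $\alpha(u_a)$ inverted.

**Theorem C.** *Let $\partial$ be a constant vector field on the space of irregular types $(Q_a)$. There is a unique $\mathbb C[[\hbar]]$-linear derivation $\delta$ of $(\mathbb C[\mathcal M][[\hbar]],\star)$ such that*
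$$\delta\mathsf A=\Theta'+[\Theta,\mathsf A],$$
$$\Theta=\mathsf g_a\big(H_a\,\partial Q_a\,H_a^{-1}+\partial\Psi_a\,\Psi_a^{-1}\big)\mathsf g_a^{-1}+\delta\mathsf g_a\,\mathsf g_a^{-1}+O(z-a)\qquad(a\in I),$$
*for a matrix $\Theta(z)$ that is rational on $\mathbb P^1$ with poles only in $I$. These derivations commute, satisfy $\delta Q_a=\partial Q_a$, extend to holomorphic functions, and kill every $M_\gamma$. At a nonresonant $y$, their joint kernel in the completed algebra is $\widehat{\mathcal B}_{\nu(y)}$.*

## 3. Proof of Proposition 1

Take $a=0$ and put $\mathsf B=\sum_{k=1}^pB_kz^{p-k}$. Give $X[k]$ degree $p-k$. Functions of the $B_k$ with denominators $\alpha(u)$ then have degree at least $0$, and $\mathsf m_j$ lowers the degree by $jp$.

**Classical diagonalization.** Since $u$ is regular, successive conjugations give $\mathsf H=e^{Y_1z}\cdots e^{Y_pz^p}$, with $Y_k$ in the span of the root vectors, such that classically
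$$\mathsf B\mathsf H=\mathsf H\mathsf D\pmod{z^{p+1}},\qquad \mathsf D=\sum_{k=0}^p\mathsf D_kz^k\ \text{ is }\mathfrak h\text{-valued}.$$
The coefficients $\mathsf H_k$ and $\mathsf D_k$ have degree $k$. For $0<k<p$, the part of $\mathsf H_k$ linear in $B_1,\dots,B_{p-1}$ is $-\sum_\alpha\alpha(u)^{-1}e_{-\alpha}[p-k]\otimes e_\alpha$.

The Poisson bracket satisfies
$$\{X[k],\mathsf B\}=-[Xz^k,\mathsf B]+z^p[X,B_k]\pmod{z^{p+1}}.$$
The first term is an infinitesimal conjugation and does not change $\mathsf D$. Hence $\{X[k],\mathsf D\}=z^p[X,B_k]_{(0)}$. Symmetrization is equivariant, so $[X[k],f]=\hbar\{X[k],f\}$ holds exactly. Therefore $\mathsf D_0,\dots,\mathsf D_{p-1}$ are central, and
$$[(h,\mathsf D_p),B_k]=\hbar[h,B_k]\qquad(h\in\mathfrak h).$$

**The quantum correction.** By the degree count, the only term of $\mathsf B\star\mathsf H-\mathsf H\star\mathsf D$ modulo $z^{p+1}$ is
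$$\frac{\hbar z^p}2\sum_{k=1}^{p-1}\big(\{B_k,\mathsf H_k\}-\{\mathsf H_k,\mathsf D_{p-k}\}\big).$$
The second bracket vanishes by centrality. The first has degree $0$, so only the linear part of $\mathsf H_k$ contributes. Since $\{e_\alpha[k],e_{-\alpha}[p-k]\}=\alpha(u)$, the whole term equals $-(p-1)\hbar\kappa z^p$.

**The residue.** We have $g^{-1}\rho g=B_0-\hbar C_{\mathfrak g}$, where
$$B_0=\sum\xi(X_i)\otimes X^i,\qquad \xi(X)=\sum(\operatorname{Ad}_gX,X^i)\,\rho(X_i).$$
The $\xi(X)$ are $-\hbar$ times the left-invariant vector fields. They commute with $\rho$, and $[\xi(X),g]=-\hbar gX$. Now (2) holds with
$$H=\mathsf H-z^p\operatorname{ad}_u^{-1}\big(B_0-(B_0)_{(0)}\big),\qquad Q'=\sum_{k<p}\mathsf D_kz^{k-p-1},\qquad \Lambda=\mathsf D_p+(B_0)_{(0)},$$
where $H$ is truncated at order $p$.

The commutators above show that $\operatorname{ad}(h,\Lambda)$ is $\hbar$ times the generator of the $T$-action $g\mapsto gt^{-1}$, $B_k\mapsto tB_kt^{-1}$. This action fixes $A$ and $\Lambda$. The remaining assertions follow. ∎

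## 4. Canonical solutions

Fix $N\ge0$ and a coordinate ball $K\Subset\widetilde{\mathcal M}$. Let $\mathscr B$ consist of the sums $\sum_{j\le N}\hbar^jf_j$, where $f_j$ is holomorphic on $K$ with bounded derivatives up to order $N-j$. By the order bound on $\mathsf m_k$, the truncated star product makes $\mathscr B$ a Banach algebra. Commutators in $\mathscr B$ raise the order in $\hbar$. All estimates below are in $\mathscr B$, with finitely many modules fixed.

Call a weight $\eta$ of $V$ *separated* on $K$ if $\operatorname{Im}\beta(\mu_v)\neq0$ on $\overline K$ for every nonzero difference $\beta=\eta'-\eta$ of weights of $V$. On a small generic ball all weights are separated. The highest and lowest weights of an irreducible module are separated on every ball.

For small $\varepsilon>0$ and each such $\beta$, one of $d_\pm=e^{\pm i(\pi/2-\varepsilon)}$, which we call $d_\beta$, satisfies
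$$\operatorname{Re}\big(d_\beta\,\beta(\mu_v)\big)>0\quad\text{on }\overline K .$$
Put $d_0=1$. Let $\Gamma$ be a closed convex cone in the $w$-plane, of angle less than $\pi$, with $d_\pm$ in its interior. We take $\Gamma\setminus0$ inside $\operatorname{Re}w>0$, except when we *tilt* it to contain $i$ or $-i$ in its interior.

**Lemma 2 (uniqueness).** *Let $n\in\{1,2\}$. For $i\le n$, let $z_i$ approach a pole in a sector $v_i$, with $|\zeta_i|=r\to0$ and $w_i$ in one of the directions $d_\pm$. Let*
$$\mathcal E=k\,\exp\Big(\sum_iQ^i(z_i)\Big)\,r^{\sum_i\Lambda^i+\hbar c'},$$
*where $k$ is invertible and independent of $r$, and $c'$ has scalar entries and weight zero in each $V_i$. Let $C$ be a constant, possibly with an extra tensor leg, each of whose nonzero weights $\beta$ in each $V_i$ has a direction $d_\beta$. If $\mathcal EC\mathcal E^{-1}\to0$ for all choices of directions, then $C=0$.*

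*Proof.* We may take $k=1$ and $C$ homogeneous of weights $(\beta_i)$. If some $\beta_i\ne0$, choose the directions $d_{\beta_i}$. Then $\operatorname{Ad}\mathcal E^{-1}$ decays exponentially on this weight space, so $C=0$. If all $\beta_i=0$, then $\operatorname{ad}(\sum\Lambda^i+\hbar c')$ raises the order in $\hbar$. So $\mathcal EC\mathcal E^{-1}$ is a polynomial in $\log r$ with constant term $C$, and it must vanish. ∎

In particular, if $\mathcal EC\mathcal E^{-1}\to C'$ and $C'$ commutes with $\mathcal E$, then $C=C'$.

Let $z_1$ lie in $v$, let $z_2\ne a$, and let $x_1,x_2$ be their coordinates for $v$. By (1), the substitution $Y=g^1g^2\widetilde Y$ turns $\nabla_1Y=0$ into
$$d\widetilde Y=\Big((g^{-1}A(z_1)g)^1dz_1+\hbar\Omega\,d\log(x_1-x_2)\Big)\widetilde Y\qquad(z_2\text{ fixed}). \tag{7}$$
We use the branch for which $\log(x_1-x_2)-\log x_1\to0$ as $x_1\to\infty$.

**Lemma 3 (existence).** *Let $\eta$ be a separated weight of $V_1$, with projector $1_\eta$. Write $w_1=w_*+s$ with $w_*\in\Gamma$. Suppose that $\omega=\partial_s\log(x_1-x_2)$ satisfies $|\omega|\le C_0/|s|$ on $s_1+\Gamma$, for some $s_1>0$. Then $\nabla_1Y=0$ has a solution*
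$$Y=g^1g^2H^1(z_1)\,Z\,E_v^1(z_1)(x_1-x_2)^{\hbar\Omega_0},\qquad Z=Z1_\eta=1_\eta+O(|s|^{-1/2p}), \tag{8}$$
*on some $s_0+\Gamma$. It is holomorphic in $z_2$. The number $s_0$ and the estimate depend on $(w_*,z_2)$ only through $C_0$ and $s_1$.*

*Proof.* Put $\mathcal E=E_v^1(z_1)(x_1-x_2)^{\hbar\Omega_0}$ and $D=\mathcal E^{-1}\partial_s\mathcal E$. Weights refer to the first leg. Since $\Gamma$ has angle less than $\pi$, $|w_1|$ is comparable to $|w_*|+|s|$. By (2) and (7), the equation becomes
$$\partial_sZ=[D,Z]+PZ,\qquad P=\hbar\omega(\Omega-\Omega_0)+O(|s|^{-1-1/p}).$$
It suffices to solve $Z=1_\eta+\mathcal KZ$, where
$$(\mathcal KZ)_{(\beta)}(s)=-\int_s^{s+d_\beta\infty}\operatorname{Ad}\big(\mathcal E(s)\mathcal E(s')^{-1}\big)(PZ)_{(\beta)}(s')\,ds' .$$

The values of $D$ commute with each other. On weight $\beta\ne0$ we have $\operatorname{ad}D=\beta(\mu_v)+O(|s|^{-1/p})$. For large $s_0$ the kernel is therefore $O(e^{-b|s'-s|})$ for some $b>0$. On weight zero, $\operatorname{ad}D$ is $O(1/|s|)$ and raises the order in $\hbar$. There the kernel is $O\big((1+\log(1+|s'-s|/|s|))^N\big)$.

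On holomorphic functions $Z=Z1_\eta$ use the norm
$$\|Z\|=\sup_s\Big(|Z_{(0)}|+|s|^{1/2p}\sum_{\beta\ne0}|Z_{(\beta)}|\Big).$$
We have $PZ=O(|s|^{-1})\|Z\|$. Since $\Omega-\Omega_0$ has no weight zero part, we also have $(PZ)_{(0)}=O(|s|^{-1-1/2p})\|Z\|$. Integration gives
$$(\mathcal KZ)_{(\beta)}=O(|s|^{-1})\|Z\|\quad(\beta\ne0),\qquad (\mathcal KZ)_{(0)}=O(|s|^{-1/2p})\|Z\|.$$
Thus $\|\mathcal K\|=O(s_0^{-1/2p})$. For large $s_0$ the Neumann series gives the solution, with the stated estimate and dependence. ∎

Until §5.3 assume that $K$ is generic. Take $V_2$ trivial and $w_*=0$, and sum (8) over $\eta$. This defines
$$F_v=gHZE_v,\qquad Z=1+O(|\zeta|^{1/2}),\qquad Z_{(\beta)}=O(|\zeta|^{p+1})\quad(\beta\ne0). \tag{9}$$
The last estimate holds because now $P=O(|s|^{-1-1/p})$.

For general $V_2$, sum (8) over $\eta$ and multiply on the right by $(g^2)^{-1}$. Call the result $W_v(z_1;z_2)$. By (3), $E_v^1g^2=g^2E_v^1x_1^{\hbar\Omega_0}$. Hence
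$$W_v=g^1(1+o(1))E_v^1(z_1)\quad\text{as }z_1\to a,\text{ locally uniformly in }z_2\ne a. \tag{10}$$
By Lemma 2, $F_v$ and $W_v$ do not depend on $w_*$ or $\Gamma$. They are natural in the modules and compatible with changes of $K$ and $N$. Also $h\in G$ sends $F_v$ to $hF_v$, so each $M_\gamma$ is $G$-invariant.

The matrix $(F_v^2)^{-1}\Lambda_b^1F_v^2$ is constant, because $\Lambda_b^1$ commutes with $A^2$. Lemma 2 and (3) give
$$\Lambda_b^1F_v^2=F_v^2(\Lambda_b^1-\delta_{ba}\hbar\Omega_0). \tag{11}$$

Next, $C=W_v^{-1}\nabla_2(W_v)$ is independent of $z_1$, because $\nabla_1$ and $\nabla_2$ commute. By (10), Cauchy's estimate in $z_2$, and (1),
$$E_v^1C(E_v^1)^{-1}\to-(g^1)^{-1}\Big(A^2(z_2)+\frac{\hbar\Omega}{z_2-a}\Big)g^1=-A^2(z_2).$$
The limit commutes with $E^1_v$, so $C=-A^2(z_2)$. Hence, for ends $\ell_i\subset v_i$, the functions
$$Y^{12}_{\ell_1\ell_2}=W_{v_1}(z_1;z_2)F^2_{v_2}(z_2),\qquad Y^{21}_{\ell_1\ell_2}=W^{21}_{v_2}(z_2;z_1)F^1_{v_1}(z_1)$$
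on $\ell_1\times\ell_2$ are killed by both $\nabla_1$ and $\nabla_2$.

## 5. Comparing two-point solutions

### 5.1 Distinct sectors

**Proposition 4.** *If $v_1\ne v_2$, then $Y^{12}_{\ell_1\ell_2}=Y^{21}_{\ell_1\ell_2}\mathsf R(\ell_1,\ell_2)$.*

*Proof.* Let $|\zeta_1|=|\zeta_2|=r\to0$. The error term in $F^2=g^2(1+O(r^{1/2}))E^2$ has weight zero in the first leg. Moving it past $E^1$, or past $(x_1-x_2)^{\hbar\Omega_0}$, costs only powers of $\log r$.

If the poles $a_1,a_2$ differ, (10) shows that both solutions have the form $g_{a_1}^1g_{a_2}^2(1+o(1))E_{v_1}^1E_{v_2}^2$. They agree by Lemma 2.

Suppose the poles agree. Closed subsectors of $v_1$ and $v_2$ have disjoint sets of directions, so $|x_1|/|x_1-x_2|$ is bounded. Lemma 3 then applies with $w_*=0$, uniformly in $z_2$. It gives
$$Y^{12}=g^1g^2(1+o(1))E_{v_1}^1E_{v_2}^2(x_1-x_2)^{\hbar\Omega_0}.$$
The same formula holds for $Y^{21}$, with $x_2-x_1$ computed in the coordinate of $v_2$. The two logarithms differ by a constant. On the central rays this constant is
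$$\log(1-e^{-i\varphi})-\log(1-e^{i\varphi})=i(\pi-\varphi).$$
Lemma 2 finishes the proof. ∎

### 5.2 One sector

The proofs of Lemmas 2 and 3 apply to (4), with $\mathcal E=e^{s\mu^1}s^{\hbar\Omega_0}$. So $J(\mu)$ is defined and holomorphic on the generic part of $\mathcal T$. Each component of that set is a tube containing an open set of imaginary points. Hence (5) holds for all generic $\mu$. Uniqueness also shows that $J(\mu)$ has total weight zero and that $J(-\mu)=J(\mu)^{21}$.

Since $\hbar\Omega$ is nilpotent, $\nabla_1$ has a Frobenius solution
$$\Phi=(1+O(z_1-z_2))(\zeta_2-\zeta_1)^{\hbar\Omega}$$
on every ball, generic or not. The matrix $C=\Phi^{-1}(\nabla_1+\nabla_2)(\Phi)$ is independent of $z_1$. Its conjugate by $(\zeta_2-\zeta_1)^{\hbar\Omega}$ is a polynomial in $\log(\zeta_2-\zeta_1)$ that tends to $-\Delta A(z_2)$. So $C=-\Delta A(z_2)$, and
$$Y^\Delta:=\Phi\,\Delta F_v(z_2)=U_v(z_1,z_2)(\zeta_2-\zeta_1)^{\hbar\Omega}$$
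is a joint solution. Here $U_v$ is holomorphic near the diagonal and $U_v(z,z)=\Delta F_v(z)$. These properties determine $U_v$, so it is invariant under flipping the legs and the variables together.

**Proposition 5.** *For $0<\zeta_1<\zeta_2$, we have $W_v(z_1;z_2)F_v^2(z_2)=Y^\Delta J(\mu_v)$.*

*Proof.* Put $s=w_1-w_2$ with $s,w_2\in\Gamma$. Then $|x_2|=O(|x_1|)$ and $|s|\le\max|x_i|^{p-1}|x_1-x_2|$. So $\omega=x_1^{1-p}/(x_1-x_2)=O(1/|s|)$, and Lemma 3 applies with $w_*=w_2$, uniformly in $w_2$.

Let $w_2\to\infty$ with $s$ fixed. Then
$$x_1-x_2\sim\zeta_2^{\,p-1}s,\qquad \zeta_2-\zeta_1\sim\zeta_2^{\,p+1}s .$$
In the variable $s$, the coefficient of (7) is $\mu_v^1+\hbar\Omega/s$ plus a holomorphic term that tends to $0$ locally uniformly on $\mathbb C$. So its normalized Frobenius solution at $s=0$ tends to $\Upsilon_0$. This gives
$$Y^\Delta=g^1g^2(\Upsilon_0(s)+o(1))\,\mathcal F,\qquad \mathcal F=\zeta_2^{(p+1)\hbar\Omega}\,\Delta E_v(z_2). \tag{12}$$

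Put $\mathcal N=E_v^1(z_2)\zeta_2^{(p-1)\hbar\Omega_0}$. Then
$$E_v^1(z_1)(x_1-x_2)^{\hbar\Omega_0}\mathcal N^{-1}\to e^{s\mu_v^1}s^{\hbar\Omega_0}.$$
By (8), the solution $(g^1g^2)^{-1}W_vg^2\mathcal N^{-1}$ of (7) stays bounded at $s=s_0$. After shrinking $K$, Montel's theorem gives convergent subsequences. By the uniformity in (8), every limit solves (4) and has the form $(1+O(|s|^{-1/2p}))e^{s\mu_v^1}s^{\hbar\Omega_0}$. So every limit equals $\Upsilon_\infty$. Therefore
$$W_vF_v^2=g^1g^2(\Upsilon_\infty(s)+o(1))\,\mathcal NE_v^2(z_2). \tag{13}$$

We have $\Delta C_{\mathfrak g}=C_{\mathfrak g}^1+C_{\mathfrak g}^2+2\Omega$ and $\Delta\kappa=\kappa^1+\kappa^2+\Omega-\Omega_0$. The value of $c$ in Proposition 1 then gives
$$\Delta c+(p+1)\Omega=c^1+c^2+(p-1)\Omega_0=-\tfrac{p+1}2(C_{\mathfrak g}^1+C_{\mathfrak g}^2)+\tfrac{p-1}2\Delta C_{\mathfrak h}.$$
The first equality says that $\mathcal NE_v^2(z_2)=\mathcal F$. The second shows that $\mathcal F$ commutes with $J(\mu_v)$.

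By (12) and (13), the constant $C=(Y^\Delta)^{-1}W_vF^2_v$ satisfies $\mathcal FC\mathcal F^{-1}\to J(\mu_v)$. Lemma 2, applied to the single module $V_1\otimes V_2$, gives $C=J(\mu_v)$. ∎

### 5.3 Removing genericity

**Proposition 6.** *Each $F_v^V$ extends holomorphically to $\widetilde{\mathcal M}$. Modulo $\hbar$, $F_v$ is $G$-valued and equals $g(1+o(1))E_v$ on the closed sector, locally uniformly on $\widetilde{\mathcal M}$.*

*Proof.* Let $V_1,V_2$ be irreducible, with a highest vector $v_+\in V_1$ and a lowest vector $v_-\in V_2$. Lemma 3 constructs the columns $W_vv_+$ and $F_vv_-$ on every ball. By Lemma 2 they agree with the previous ones on generic sub-balls, so they are globally holomorphic. By Proposition 5,
$$\Delta F_v(z_2)\,J(\mu_v)(v_+\otimes v_-)=\Phi^{-1}W_vF_v^2(v_+\otimes v_-)$$
is globally holomorphic. So is $J(\mu_v)$, by (5).

Every weight vector of $V$ equals $f(v_+\otimes v_-)$ for some irreducible $V_1,V_2$ and some morphism $f:V_1\otimes V_2\to V$ [PRV, Theorem 2.1]. Apply this to a weight basis of $V$. The vectors $f(J(\mu_v)(v_+\otimes v_-))$ form a holomorphic matrix congruent to $1$ modulo $\hbar$. The product of $F_v^V$ with this matrix is holomorphic, so $F_v^V$ is holomorphic.

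Modulo $\hbar$, Proposition 5 says that $\Delta F_v=F_v^1F_v^2$. So $F_v$ is $G$-valued modulo $\hbar$, and in particular invertible. Also $F_vf(v_+\otimes v_-)=f(F_vv_+\otimes F_vv_-)$ modulo $\hbar$. The asymptotics follow from those of the extremal columns, using tilted cones. ∎

## 6. Proof of Theorem A

Existence and uniqueness of $F_v$ are now proved. By the identity theorem it suffices to check the relations on generic balls.

In this section multiply $F_v$, $W_v$ and $U_v$ on the right by $\Psi_a$, $\Psi_a^1$ and $\Delta\Psi_a$ respectively. The matrix $\Psi_a$ has weight zero and central entries, and it commutes with $L$. So (11) and Proposition 4 are unchanged. By (5), Proposition 5 and its flip become
$$Y^{12}=U_v(\zeta_2-\zeta_1)^{\hbar\Omega}J_v,\qquad Y^{21}=U_v(\zeta_1-\zeta_2)^{\hbar\Omega}J_v^{21}. \tag{14}$$
If $\ell_2$ is counterclockwise from $\ell_1$ in the same sector, then $\log(\zeta_2-\zeta_1)=\log(\zeta_1-\zeta_2)+\pi i$. In the clockwise case the sign is reversed. Together with Proposition 4, this gives
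$$Y^{12}_{\ell_1\ell_2}=Y^{21}_{\ell_1\ell_2}\,\mathsf R(\ell_1,\ell_2)\qquad\text{for all distinct ends.} \tag{15}$$

**(E).** Continue all solutions over the square $\gamma_1\times\gamma_2$, which avoids the diagonal. For $\ell\in\{\ell_1,\ell_1'\}$ and $m\in\{\ell_2,\ell_2'\}$, the definitions give
$$Y^{12}_{\ell\ell_2}=Y^{12}_{\ell\ell_2'}M^2_{\gamma_2},\qquad Y^{21}_{\ell_1m}=Y^{21}_{\ell_1'm}M^1_{\gamma_1}.$$
Move $z_2$ first and then $z_1$, using (15) in between. This gives
$$Y^{12}_{\ell_1\ell_2}=Y^{21}_{\ell_1'\ell_2'}\,M^1_{\gamma_1}\mathsf R(\ell_1,\ell_2')M^2_{\gamma_2}. \tag{16}$$
Moving $z_1$ first gives
$$Y^{12}_{\ell_1\ell_2}=Y^{21}_{\ell_1'\ell_2'}\,\mathsf R(\ell_1',\ell_2')M^2_{\gamma_2}\mathsf R(\ell_1',\ell_2)^{-1}M^1_{\gamma_1}\mathsf R(\ell_1,\ell_2).$$
Comparing the two proves (E).

**(F).** Apply (16) to close parallel copies $\gamma_1,\gamma_2$ of $\gamma$, with $\gamma_1$ on the left. Move $z_1,z_2$ side by side, and write $\zeta'$ for the coordinate of $v'$.

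At the start, $\arg(\zeta_2-\zeta_1)=\arg\zeta(\ell)-\pi/2$. At the end, $\arg(\zeta_1'-\zeta_2')=\arg\zeta'(\ell')-\pi/2$. In between, $z_2-z_1$ turns with the tangent of $\gamma$. So continuation along $\gamma$ gives
$$(\zeta_2-\zeta_1)^{\hbar\Omega}=(\zeta_1'-\zeta_2')^{\hbar\Omega}e^{i\tau(\gamma)\hbar\Omega},\qquad U_v=U_{v'}\Delta M_\gamma .$$
Substituting (14) into (16) proves (F).

**(T).** Let $v'=(a,j+1)$. Using tilted cones, both $F_v$ and $F_{v'}$ keep their asymptotics on the ray $\arg\zeta_v=\pi/2p$. On that ray $w_v\in-i\mathbb R_+$ and $E_v=E_{v'}e^{\pi iL/p}$. So $C=M_{\sigma_v}e^{-\pi iL/p}-1$ satisfies $E_{v'}CE_{v'}^{-1}\to0$.

As in Lemma 2, $C_{(0)}=0$, and $C_{(\beta)}=0$ wherever $\operatorname{Im}\beta(\mu_v)>0$. For a nonzero weight $\beta$ excluded by (T), this inequality holds on a nonempty open set. Hence $C_{(\beta)}$ vanishes identically.

**(W)** follows from (11). ∎

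## 7. Proof of Theorem B

**The classical map.** We first show that $(\nu,Q)$ is a local biholomorphism at a nonresonant $y$. Its source and target both have dimension
$$\sum_{a\in I}(p_a\dim G+\dim T)+(|\Sigma|-1)\dim G.$$
Take a tangent vector of $\widetilde{\mathcal M}$ above $y$ that kills $\nu$ and $Q$, and denote derivatives along it by dots. By (T), $\dot\Lambda_a=0$. The $\mathfrak g$-valued function $\Xi=\dot F_vF_v^{-1}$ is independent of $v$ and single-valued on $\mathbb C\setminus\Sigma$. By Proposition 6 it tends to $\dot g_ag_a^{-1}$ at each $a\in I$.

It also satisfies $\Xi'=[A,\Xi]+\dot A$. So it has moderate growth at the simple poles, including $\infty$, and is meromorphic there. The leading coefficient of a pole of $\Xi$ would be an eigenvector of the adjoint residue with nonzero integer eigenvalue. This is excluded, so $\Xi$ is constant. Then $\dot A=[\Xi,A]$ and $\dot g_a=\Xi g_a$, so the vector is tangent to the $G$-orbit. This proves the claim.

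Nonresonant points exist and $\mathcal M_B$ is irreducible. Hence $\nu^*$ is injective on $\mathbb C[\mathcal M_B]$.

**Flatness and injectivity.** Theorem A shows that $\nu_\hbar$ is a homomorphism. Modulo $\hbar$, (F) says that the entries of $\mathbf M_\gamma$ multiply like matrix coefficients in $\mathbb C[G]$. Relation (E) says that entries of different arcs commute. The remaining relations place the Stokes matrices at each pole in alternating Borel subgroups, with a common torus part. Thus $\mathcal B/\hbar\mathcal B=\mathbb C[\mathcal M_B]$, and $\nu_\hbar$ reduces to $\nu^*$.

A linear section $\mathbb C[\mathcal M_B]\to\mathcal B$ extends, by completeness, to a surjection $\mathbb C[\mathcal M_B][[\hbar]]\to\mathcal B$. Its composite with $\nu_\hbar$ is injective modulo $\hbar$ and has torsion-free target, so the composite is injective. Therefore the surjection is bijective, which proves flatness, and $\nu_\hbar$ is injective.

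**The local isomorphism.** Give local coordinates at $y$ degree $1$, and give $\hbar$ degree $2$. The order bound on $\mathsf m_k$ shows that $\star$ respects the resulting filtration. So $\nu_\hbar$ extends to completions and defines the map (6).

Let $\mathfrak n\subset\mathcal B$ be the maximal ideal of $\nu(y)$. The quotients $\mathcal B/\mathfrak n^k$ are finite-dimensional, so completion commutes with reduction modulo $\hbar$. Thus (6) reduces to the isomorphism of complete local rings induced by $(\nu,Q)$. Both sides of (6) are $\hbar$-adically complete and separated, and the target is torsion-free. Hence (6) is an isomorphism. ∎

## 8. Proof of Theorem C

The second equation of the theorem determines the polar parts of $\Theta$. Since $\mathsf g_o=1$, it also determines the constant term at $o$, and hence $\Theta$. The two equations then express $\delta\mathsf g_a$ and $\delta\mathsf A$ with entries in $\mathbb C[\mathcal M][[\hbar]]$. The entries of $\mathsf g_a$ and $\mathsf A$, together with the $\alpha(u_a)^{-1}$, generate this algebra topologically. This proves uniqueness.

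For existence, use Baire's theorem to choose a point $y$ that is generic for every $V$ and nonresonant in every $\operatorname{End}V$. Transport $\partial$, acting on the variables $t$, through (6). We obtain commuting continuous derivations $\delta$ of the completed algebra, with $\delta M_\gamma=0$ and $\delta Q_a=\partial Q_a$. By (T), $\delta\Lambda_a=0$. Each Taylor coefficient of $\delta f$ depends on finitely many Taylor coefficients of $f$. So $\delta$ commutes with analytic continuation in $z$ and preserves coefficientwise estimates.

Put $\mathsf F_v=g_o^{-1}F_v\Psi_a$ and $\Theta=\delta\mathsf F_v\,\mathsf F_v^{-1}$. Then $\Theta$ is independent of $v$ and single-valued, and $\delta\mathsf A=\Theta'+[\Theta,\mathsf A]$. The argument of §7, applied in each finite-dimensional quotient, shows that $\Theta$ is holomorphic at the simple poles and at $\infty$.

Near $a\in I$, write $\mathsf F_v=\mathsf g_aHZE_v\Psi_a$ as in (9). On closed sectors we have
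$$\delta(HZ)=o(1),\qquad \delta E_v\,E_v^{-1}=\partial Q,\qquad Z\,\partial Q\,Z^{-1}=\partial Q+O(\zeta).$$
The last estimate uses $Z_{(\beta)}=O(|\zeta|^{p+1})$. These give the stated expansion of $\Theta$, so $\Theta$ is rational. By the first paragraph, $\delta$ preserves $\mathbb C[\mathcal M][[\hbar]]$.

Write $\delta=\sum\hbar^k\delta_k$. The Leibniz rule expresses $\delta_k(ff')-f\delta_kf'-f'\delta_kf$ through the $\mathsf m_j$ and the $\delta_l$ with $l<k$. By induction, each $\delta_k$ is a differential operator. So $\delta$ extends to holomorphic functions. The Taylor series of $\delta M_\gamma$ vanishes at $y$, so $\delta M_\gamma=0$ everywhere.

At any nonresonant point, (6) therefore identifies the derivations with the constant vector fields in $t$. Their joint kernel is the completion of $\mathcal B$. ∎

## 9. The case of $GL_n$ and one pole

Take $G=GL_n$ with the trace form, $\Sigma=I=\{0\}$, $p>1$ and $V=\mathbb C^n$. Then $\Omega$ is the flip, and $C_{\mathfrak g}$ and $c$ are scalars. Up to a scalar residue, $g^{-1}Ag=\sum_{k=0}^pB_kz^{-k-1}$. This is the coefficient matrix of [X2], whose parameter is $-\hbar$ and whose $\delta P$ is our $\Omega_0$.

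For odd $j$, the matrix $R=R_v$ is a Stokes matrix of (4) [TLX], triangular with diagonal part $q^{\Omega_0}$. On each two-dimensional weight space, $\Omega R=J^{-1}\Omega q^\Omega J$ has trace $q-q^{-1}$. Hence
$$R=q^{\Omega_0}+(q-q^{-1})\sum_{k<l}E_{kl}\otimes E_{lk}.$$
The $R$-matrix of [X2] is $(R^{21})^{-1}$.

Xu's normalization replaces $F_{(0,j)}\Psi$ by $F_{(0,j)}e^{i(\theta_0+j\pi/p)L}$ for $j\in\mathbb Z$. This makes the Stokes matrices $S_j$ unipotent. By (11), the Cartan factor in (15) becomes $q^{\Omega_0}$ for sectors $j<k<j+2p$, and $q^{-\Omega_0}$ in the reverse order. The matrices $R_j$ are unchanged, since they commute with $\Omega_0$ and have total weight zero. Applying (E) to distant, adjacent and nested Stokes arcs gives
$$S_j^1q^{\Omega_0}S_k^2=q^{\Omega_0}S_k^2q^{-\Omega_0}S_j^1q^{\Omega_0}\qquad(1<k-j<2p-1),$$
$$S_j^1q^{\Omega_0}S_{j+1}^2=q^{\Omega_0}S_{j+1}^2R_{j+1}^{-1}S_j^1q^{\Omega_0},$$
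$$R_jS_j^1q^{\Omega_0}S_j^2=S_j^2q^{\Omega_0}S_j^1R_j .$$
Together with the exponential of (W), these are the six relations of [X2, Theorem 1.1].

Xu's algebra $U_\hbar^{(p)}(R)$ reduces modulo $\hbar$ to the functions on $(N_-\times N_+)^p\times T$, and the origin is nonresonant. So the argument of §7 applies to it. His algebra is a flat deformation and his homomorphism is injective. After completing the source and adjoining the central entries of his $D_2,\dots,D_p$, it becomes an isomorphism onto his completed coefficient algebra.
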